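\documentclass[11pt]{amsart}
\usepackage[left=3.2cm,right=3.2cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Po{\mathbb{H}}
\def\Ga{\mathbb{G}_a}
\def\Qb{\overline{\Q}}
\def\HdR{H^1_{\mathrm{dR}}}
\def\PSL{\mathrm{PSL}_2}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Values of Ramanujan systems of hyperbolic triangles]{Ramanujan systems of hyperbolic triangles and algebraic independence of values}
\author{Claude}
\date{Autonomous unpublished manuscript}
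\subjclass[2020]{11J91, 11F03 (primary), 11J89, 33C05, 34A34 (secondary)}
\keywords{Ramanujan systems, triangle groups, modular embeddings, algebraic independence, periods}

\begin{document}

\begin{abstract}
Bogo and Nikdelan attached to a triangle group $\Delta(n,m,\infty)$ one Ramanujan system for each of the $h$ components of its modular embedding, with solutions that are algebraically independent as functions. We pass from the functions to their values. The first part of the paper bounds the space of degree one cohomology classes of an abelian variety that are rational, in both the Betti and the de Rham sense, over a field of transcendence degree one. The second part deduces that, at every point of the upper half-plane, the solutions of any set of more than $h/2$ systems take two algebraically independent values. This extends Chudnovsky's theorem on $E_2,E_4,E_6$ to all the groups $\Delta(n,m,\infty)$. The number two is optimal for the non-arithmetic group $\Delta(2,5,\infty)$. We also compute the joint transcendence degree of the solutions as functions.
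\end{abstract}
\maketitle

\section{Introduction}

The Eisenstein series $P=E_2/12$, $Q=E_4$, $R=E_6$ solve Ramanujan's system
\begin{equation}\label{eq:ram}
DP=P^2-\frac{Q}{144},\qquad DQ=4PQ-\frac R3,\qquad DR=6PR-\frac{Q^2}{2},
\end{equation}
where $D=(2\pi i)^{-1}d/d\tau$. Mahler~\cite{Mahler} showed that they are algebraically independent as functions. The corresponding results on their values lie deeper. Chudnovsky~\cite[Ch.~7, Theorem~3.1]{Chud} proved that for every $\tau\in\Po$ two of the numbers $P(\tau),Q(\tau),R(\tau)$ are algebraically independent over $\Q$. Nesterenko~\cite{Nest} obtained three such numbers after adjoining $e^{2\pi i\tau}$.

Bogo and Nikdelan~\cite[Theorem~3.1]{BN} extended~\eqref{eq:ram} to the triangle groups $\Delta(n,m,\infty)$. Such a group has a modular embedding $(\phi_j)_{j=1}^h\colon\Po\to\Po^h$, constructed by Cohen and Wolfart~\cite{CW}. The component $\phi_j$ maps the fundamental triangle onto a triangle with angles $(\pi k_j/n,\pi r_j/m,0)$. Put $N_j=mn-mk_j-nr_j$. The $j$-th system is
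\begin{equation}\label{eq:sys}
\left\{
\begin{aligned}
D_jP_j&=P_j^2-\Bigl(\frac{N_j}{2mn}\Bigr)^2Q_j^{m-2r_j}R_j^{n-2k_j}\\
D_jQ_j&=\frac{2n}{N_j}P_jQ_j-\frac1m R_j^{n-k_j}Q_j^{1-r_j}\\
D_jR_j&=\frac{2m}{N_j}P_jR_j-\frac1n Q_j^{m-r_j}R_j^{1-k_j},
\end{aligned}
\right.
\end{equation}
where $D_j$ is a constant multiple of $d/d\phi_j$. Their theorem provides, for each $j$, algebraically independent holomorphic solutions $P_j,Q_j,R_j$ on $\Po$. The last two are twisted modular forms in the sense of M\"oller and Zagier~\cite{MZ}, and $t=1-R_j^n/Q_j^m$ is a Hauptmodul that does not depend on $j$. As in~\eqref{eq:ram}, we scale $D_j$ so that $Q_j(\infty)=R_j(\infty)=1$; see Section~\ref{sec:tri}.

More is now known about functions of this kind. Bogo and Li~\cite{BL} described the twisted modular forms on non-cocompact groups of genus zero. Bl\'azquez-Sanz, Casale, Freitag and Nagloo~\cite{BCFN} proved the Ax--Schanuel theorem with derivatives for all Fuchsian groups of the first kind.

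Much less is known about the values. The finitely many arithmetic groups $\Delta(n,m,\infty)$ inherit the theorems of Chudnovsky and Nesterenko by commensurability. For the other groups, W\"ustholz's analytic subgroup theorem yields transcendence results (see~\cite{Wolfart,CW}), but it only detects linear relations between periods. Pellarin~\cite{Pell} proved multiplicity estimates of Nesterenko's type for triangle groups. However, Nesterenko's method also needs integral Fourier coefficients, and these are not available in the non-arithmetic case~\cite{MS}.

Our main result (Theorem~\ref{thm:main}) extends Chudnovsky's theorem to all $\Delta(n,m,\infty)$.

\begin{theorem*}
Let $\frac1n+\frac1m<1$ and let $J\subset\{1,\dots,h\}$.
\begin{enumerate}[wide=0pt]
\item If $|J|>h/2$, then for every $\tau\in\Po$ at least two of the numbers
\[
P_j(\tau),\quad Q_j(\tau),\quad R_j(\tau)\qquad(j\in J)
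\]
are algebraically independent over $\Q$.
\item If the pairs $(k_j,r_j)$, $j\in J$, are distinct, then the $3|J|+1$ functions $t$ and $\phi_j,P_j,Q_j$ $(j\in J)$ are algebraically independent over $\C$.
\end{enumerate}
\end{theorem*}

Part (1) is the substance of the paper. It makes no assumption on $\tau$ or on $t(\tau)$. The number two cannot be replaced by three, even for the non-arithmetic group $\Delta(2,5,\infty)$ with all its systems taken together (Section~\ref{sec:25}). Part (2) strengthens the functional statement of~\cite{BN} from one system to all systems at once. It follows from a standard monodromy argument, in the tradition of~\cite{Mahler,BZ}.

We deduce part (1) from the following result (Theorem~\ref{thm:ab}), whose constant $\frac12$ is optimal.

\begin{theorem*}
Let $L\subset\C$ be an algebraically closed field of transcendence degree at most one, and let $A$ be an abelian variety over $L$. For every $\Q$-subspace $U\subset H^1(A,\Q)$,
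\[
\dim_L\bigl((U\otimes L)\cap\HdR(A/L)\bigr)\le\tfrac12\dim_\Q U .
\]
\end{theorem*}

The case $\dim A=\dim U=1$ is Chudnovsky's theorem, and the proof follows his method. The closest earlier work in higher dimension is that of Vasil'ev~\cite{Vas} and Grinspan~\cite{Grin}, who found two algebraically independent numbers among the periods of $\dim A+1$ independent de Rham classes. This corresponds to $U=H^1(A,\Q)$. In our situation that case gives part (1) only after $\pi$ and the numbers $\phi_j(\tau)$ are added to the list. We remove them by taking for $U$ a space dual to cycles that vanish at the cusp.

On the way we prove an algebraic independence theorem for values of Gauss functions $F(\alpha,\beta;1;z)$ with arbitrary rational $\alpha,\beta\in(0,1)$ (Proposition~\ref{prop:hyp}), and one for the periods of any abelian variety along a single cycle (Corollary~\ref{cor:mult}).

Two natural statements are not reached. One expects part (1) to hold for a single index $j$. We do not prove this for non-arithmetic groups; for $\Delta(2,5,\infty)$ it would imply the algebraic independence of $\pi$ and $\Gamma(1/5)^2/\Gamma(2/5)$, which to our knowledge is open. Nor do we obtain an analogue of Nesterenko's third number.

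\section{Periods over fields of transcendence degree one}

\subsection{Tools from transcendence theory}
We use two published results, in the following forms.

\smallskip
\noindent\emph{Gelfond's criterion}~\cite[Ch.~5]{Wald}. Let $\theta\in\C$, and let $(s_D)$ be an increasing unbounded sequence with $s_{D+1}\le2s_D$. Suppose that for all large $D$ there is a non-zero $B_D\in\Z[X]$ with degree and logarithmic height at most $s_D$, and that $s_D^{-2}\log|B_D(\theta)|\to-\infty$. Then $\theta$ is algebraic.

\smallskip
\noindent\emph{Philippon's zero estimate}~\cite[Th\'eor\`eme~2.1]{Phil}. Let $G$ be a connected commutative complex algebraic group of dimension $d$ with a fixed projective embedding, and let $W\subset\Lie G$ be a subspace. There is a constant $C$ with the following property. Let $\Sigma\subset G$ be a finite set containing $0$, and let $D,T$ be positive integers. Suppose that a form of degree $D$, not identically zero on $G$, vanishes to order $>dT$ along $W$ at every sum of $d$ elements of $\Sigma$. Then there is a connected algebraic subgroup $H\ne G$ such that
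\begin{equation}\label{eq:zero}
T^{w}\cdot|(\Sigma+H)/H|\le C\,D^{\dim G/H},\qquad w=\dim W/(W\cap\Lie H).
\end{equation}

\smallskip
We also need a Schwarz lemma, which goes back to Bombieri and Lang~\cite{BoLa}. For an entire function $\Phi$ on $\C^g$ let $|\Phi|_\rho$ be its maximum modulus on the Euclidean ball $|z|\le\rho$. For a lattice $\Lambda\subset\C^g$ of rank $2g$ put $\Lambda(S)=\{\lambda\in\Lambda:|\lambda|\le S\}$.

\begin{lemma}\label{lem:schwarz}
There is $c_0=c_0(\Lambda)>0$ such that, if $S\ge1$ and $\Phi$ vanishes to order at least $T$ at every point of $\Lambda(S)$, then
$|\Phi|_{2S}\le e^{-c_0TS^2}|\Phi|_{10S}$.
\end{lemma}

\begin{proof}
Assume $\Phi\neq0$. Let $M(z,\rho)$ be the mean of $\log|\Phi|$ on the sphere of centre $z$ and radius $\rho$. Let $\nu(z,\rho)$ be the volume of the divisor of $\Phi$ inside this sphere, divided by the volume of a ball of radius $\rho$ in $\C^{g-1}$. By the formulae of Jensen and Lelong (see~\cite{BoLa}), $\nu(z,\rho)$ is non-decreasing in $\rho$, is at least $\mathrm{ord}_z\Phi$, and
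\[
M(z,\rho_2)-M(z,\rho_1)=\int_{\rho_1}^{\rho_2}\nu(z,\rho)\,\frac{d\rho}{\rho}.
\]
Choose $\rho_0\le1$ such that the balls of radius $\rho_0$ around the points of $\Lambda$ are disjoint. If $|z|\le2S$, the ball of centre $z$ and radius $4S$ contains those centred in $\Lambda(S)$. Hence
\[
\nu(z,4S)\ge T\,|\Lambda(S)|\,(\rho_0/4S)^{2g-2}\gg TS^2 .
\]
The lemma follows from $\log|\Phi(z)|\le M(z,4S)\le M(z,8S)-\nu(z,4S)\log2$.
\end{proof}

\subsection{Betti and de Rham classes on abelian varieties}
Let $A$ be an abelian variety over a field $L\subset\C$. We regard $H^1(A,\Q)\otimes L$ and $\HdR(A/L)$ as two $L$-structures on $H^1(A,\C)$. For a subspace $U\subset H^1(A,\Q)$ put
\[
X(U):=(U\otimes L)\cap\HdR(A/L).
\]

\begin{theo}\label{thm:ab}
If $L$ is algebraically closed and $\trdeg_\Q L\le1$, then $\dim_LX(U)\le\frac12\dim_\Q U$ for every $U$.
\end{theo}

\begin{proof}
Suppose not. Put $g=\dim A$ and $\Lambda=H_1(A,\Z)$.

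\smallskip
\noindent\emph{Step 1: choice of $U$.} Among the subspaces with $X(U)\ne0$ choose one for which
\[
\mu:=\ell/r,\qquad \ell:=\dim_\Q U,\quad r:=\dim_LX(U),
\]
is minimal. Then $1\le\mu<2$. A basis $\xi_1,\dots,\xi_r$ of $X(U)$ defines a period map $\xi\colon\Lambda\to L^r$. Its image has rank at most $\ell$. It spans $\C^r$, since the $\xi_i$ are linearly independent over $\C$. We claim that for every complex subspace $Y\subset\C^r$
\begin{equation}\label{eq:ss}
\operatorname{rank}\bigl((\xi(\Lambda)+Y)/Y\bigr)\ge\mu\,(r-\dim Y).
\end{equation}
Indeed, let $\Lambda'=\xi^{-1}(Y)$ and let $U'\subset H^1(A,\Q)$ be its annihilator. The left side of~\eqref{eq:ss} is $\dim U'$. The $L$-span of $\xi(\Lambda')$ has dimension at most $\dim Y$. So at least $r-\dim Y$ independent $L$-linear combinations of the $\xi_i$ vanish on $\Lambda'$. They lie in $X(U')$, and~\eqref{eq:ss} follows from the minimality of $\mu$.

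\smallskip
\noindent\emph{Step 2: a vector extension of $A$.} Let $0\to V\to E\to A\to0$ be the universal vector extension. Recall that $\Lie E$ is the dual of $\HdR(A/L)$, and that the kernel of $\exp_E$ is $\Lambda$, embedded by integration~\cite[\S10.1]{Del}. Thus $\xi$ is the restriction of a linear map $\xi\colon\Lie E_\C\to\C^r$ defined over $L$. Put
\[
G:=(E\times\Ga^r)/\{(v,\xi(v)):v\in V\}.
\]
This is an extension of $A$ by $\Ga^r$ over $L$, of dimension $d=g+r$. Define $\psi\colon\Lie G_\C\to\C^r$ by $\psi(e,y)=y-\xi(e)$, and let $W=\ker\psi$. The map $\psi$ is the identity on $\Lie\Ga^r$, so $W$ projects isomorphically onto $\Lie A_\C$. A basis $\partial_1,\dots,\partial_g$ of $W$ defined over $L$ identifies $W$ with $\C^g$, and $\Lambda$ with a lattice in $\C^g$. The point of $W$ corresponding to $\lambda\in\Lambda$ is the class of $(\lambda,\xi(\lambda))$. Therefore
\begin{equation}\label{eq:exp}
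\exp_G(\lambda)=\xi(\lambda)\in\Ga^r\qquad(\lambda\in\Lambda\subset W).
\end{equation}

Let $A^\circ\subset A$ be the complement of a hyperplane section, defined over $L$, that misses $0$. Write $L[A^\circ]=L[x_1,\dots,x_M]$ with $x_1,\dots,x_g$ algebraically independent. Since $A^\circ$ is affine, the $\Ga^r$-torsor $G$ is trivial over it. Let $y=(y_1,\dots,y_r)$ be the fibre coordinates of a trivialization with $y(0)=0$. The invariant vector fields $\partial_i$ preserve the ring $L[A^\circ][y]$. Composing with $\exp_G$, we view $x$ and $y$ as meromorphic functions on $\C^g$, holomorphic at the points of $\Lambda$. By~\eqref{eq:exp},
\[
x(z+\lambda)=x(z),\qquad y(z+\lambda)=y(z)+\xi(\lambda).
\]
Let $\Theta$ be a power of the canonical theta function of the hyperplane section, so large that all $\Theta x_i$ and $\Theta y_i$ are entire. The functional equation of $\Theta$ gives a constant $c_1>0$ with
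\begin{equation}\label{eq:theta}
|\Theta|_\rho,\ |\Theta x_i|_\rho,\ |\Theta y_i|_\rho\le e^{c_1(1+\rho^2)},\qquad |\Theta(\lambda)|\ge|\Theta(0)|>0\quad(\lambda\in\Lambda).
\end{equation}

\smallskip
\noindent\emph{Step 3: sizes.} Express the $\partial_ix_l$ and $\partial_iy_l$ as polynomials in $x,y$ over $L$. Let $\mathcal C\subset L$ be the finite set formed by their coefficients, the numbers $x_l(0)$, and the coordinates of $\xi$ on a basis of $\Lambda$. Since $\trdeg L\le1$, there are a transcendental $\theta\in\C$ and a number $\vartheta$, integral over $\Z[\theta]$, with $\mathcal C\subset\Q(\theta,\vartheta)$. Let $\mathcal O=\Z[\theta,\vartheta]$, and choose $0\ne q\in\Z[\theta]$ with $q\,\mathcal C\subset\mathcal O$.

Let $D$ be a large integer; no implied constant below depends on $D$. Every element of $\mathcal O$ is uniquely a sum $\sum_ib_i(\theta)\vartheta^i$, with $b_i\in\Z[X]$ and $0\le i<[\Q(\theta,\vartheta):\Q(\theta)]$. We call it \emph{moderate} if the $b_i$ have degree $O(D)$ and logarithmic height $O(D\log D)$.

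Let $\mathsf m$ be a monomial in $x,y$ of degree at most $D$. Let $\kappa\in\Z_{\ge0}^g$ and $\lambda\in\Lambda$ satisfy $|\kappa|=O(D)$ and $|\lambda|\le D$. Each differentiation raises the degree by $O(1)$ and multiplies the sum of the absolute values of the integer coefficients by $O(D)$. So $\partial^\kappa\mathsf m(\lambda)$ is a polynomial in the elements of $\mathcal C$, of degree $O(D)$, with integer coefficients bounded by $e^{O(D\log D)}$. Consequently
\begin{equation}\label{eq:mod}
q^{cD}\,\partial^\kappa\mathsf m(\lambda)\ \text{ is a moderate element of }\mathcal O,
\end{equation}
where the integer $c$ and the implied constants depend only on the fixed data and on the bound for $|\kappa|/D$.

\smallskip
\noindent\emph{Step 4: the auxiliary function.} Fix an integer $C_0$ with $c_0C_0\ge101c_1+1$, and put
\[
T=C_0D,\qquad S=\varepsilon D^{1/\mu},
\]
with a constant $\varepsilon\in(0,1)$ to be chosen. We look for $f=\sum_{\mathsf m}p_{\mathsf m}(\theta)\,\mathsf m$ such that
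\begin{equation}\label{eq:van}
\partial^\kappa f(\lambda)=0\qquad\text{for }|\kappa|<T,\ \lambda\in\Lambda(S).
\end{equation}
Here $\mathsf m$ runs over the monomials of degree at most $D$ in $x_1,\dots,x_g,y_1,\dots,y_r$, and $p_{\mathsf m}\in\Z[X]$ has degree less than $D$. There are $\gg D^{g+r+1}$ unknown integers.

The number $\partial^\kappa f(\lambda)$ depends on $\lambda$ only through $\xi(\lambda)$, which takes $O(S^\ell)=O(\varepsilon^\ell D^r)$ values on $\Lambda(S)$. By~\eqref{eq:mod}, the conditions~\eqref{eq:van} amount to $O(\varepsilon^\ell D^{g+r+1})$ linear equations with integer coefficients bounded by $e^{O(D\log D)}$. These implied constants do not depend on $\varepsilon$. Fix $\varepsilon$ so small that there are at least twice as many unknowns as equations. Siegel's lemma gives polynomials $p_{\mathsf m}$, not all zero, of logarithmic height $O(D\log D)$. Since $\theta$ is transcendental, $f$ is a non-zero rational function on $G_\C$.

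The function $\Phi=\Theta^Df$ is entire, and $\log|\Phi|_{10S}\le101c_1DS^2+O(D\log D)$ by~\eqref{eq:theta}. Lemma~\ref{lem:schwarz} and the choice of $C_0$ give
\begin{equation}\label{eq:small}
\log|\Phi|_{2S}\le-DS^2+O(D\log D).
\end{equation}

\smallskip
\noindent\emph{Step 5: a non-zero derivative.} Suppose that $f$ vanishes to order $>dT'$ at every point of $\Lambda(S)$. We show that $T'=O(D)$. Fix a projective embedding of $G$, and write the $x_i,y_i$ as quotients of forms with a common denominator. Clearing denominators turns $f$ into a form of degree $O(D)$, not identically zero on $G$. It vanishes to order $>dT'$ along $W$ on $\xi(\Lambda(S))$. The zero estimate, applied with $\Sigma=\xi(\Lambda(S/d))$, yields a subgroup $H\neq G$ as in~\eqref{eq:zero}.

Put $Y=\psi(\Lie H)$ and $r'=r-\dim Y$. Then $\dim G/H=w+r'$. The group $H\cap\Ga^r$ is a vector subspace, and it is contained in $Y$. So $|(\Sigma+H)/H|$ is at least the number of classes of $\Sigma$ modulo $Y$. By~\eqref{eq:ss}, at least $\mu r'$ vectors of a fixed basis of $\Lambda$ have $\Z$-independent images in $\C^r/Y$. Hence
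\[
|(\Sigma+H)/H|\gg S^{\mu r'}\gg D^{r'},
\]
uniformly in $H$, and~\eqref{eq:zero} becomes $(T')^w\ll D^w$. If $w=0$, then $H$ contains $\exp_G(W)$. By~\eqref{eq:exp} it then contains $\Ga^r$, which is the Zariski closure of $\xi(\Lambda)$, and so $H=G$. This is excluded. Thus $w\ge1$ and $T'=O(D)$.

\smallskip
\noindent\emph{Step 6: conclusion.} By Step 5 there are $\lambda\in\Lambda(S)$ and $\kappa$ with $|\kappa|=O(D)$ and $\partial^\kappa f(\lambda)\ne0$. Take $|\kappa|$ minimal for this $\lambda$, so that $\partial^\kappa\Phi(\lambda)=\Theta(\lambda)^D\partial^\kappa f(\lambda)$. By~\eqref{eq:mod}, $b=q^{cD}\partial^\kappa f(\lambda)$ is a non-zero moderate element of $\mathcal O$. Cauchy's inequality on the unit polydisc around $\lambda$, together with~\eqref{eq:theta} and~\eqref{eq:small}, gives $\log|b|\le-DS^2+O(D\log D)$.

The conjugates of $b$ over $\Q(\theta)$ are bounded by $e^{O(D\log D)}$. The norm of $b$ is therefore $B_D(\theta)$, where $B_D\in\Z[X]$ is non-zero, has degree and logarithmic height $O(D\log D)$, and satisfies
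\[
\log|B_D(\theta)|\le-\varepsilon^2D^{1+2/\mu}+O(D\log D).
\]
Since $1+2/\mu>2$, Gelfond's criterion shows that $\theta$ is algebraic, a contradiction.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $A$ be a power of an elliptic curve over $\Qb$ with complex multiplication, let $\omega$ be a non-zero period of the first kind of that curve, and let $U=H^1(A,\Q)$. For $L=\overline{\Q(\omega)}$ the space $X(U)$ contains the holomorphic classes, so equality holds in Theorem~\ref{thm:ab}. For $L=\overline{\Q(\omega,\pi)}$ it is all of $\HdR(A/L)$, so the theorem fails in transcendence degree two.
\end{rem}

We shall use the theorem in its dual form.

\begin{coro}[Cycles]\label{cor:dual}
Let $L$ and $A$ be as in Theorem~\ref{thm:ab}, and let $U\subset H_1(A,\Q)$ be a subspace. The elements $\delta\in U\otimes L$ such that
\[
\frac1{2\pi i}\int_\delta\eta\in L\qquad\text{for all }\eta\in\HdR(A/L)
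\]
form an $L$-vector space of dimension at most $\frac12\dim_\Q U$.
\end{coro}

\begin{proof}
Let $A^\vee$ be the dual abelian variety. The Poincar\'e bundle identifies $H^1(A^\vee,\Q)$ with $H_1(A,\Q)$. This identification carries $\HdR(A^\vee/L)$ onto $2\pi i$ times the dual of $\HdR(A/L)$; see~\cite[\S10.2]{Del}. For a Jacobian this is Riemann's bilinear relation for differentials of the second kind. The space in question is thus $X(U)$ for $A^\vee$.
\end{proof}

\begin{coro}[Periods along one cycle]\label{cor:mult}
Let $A$ be an abelian variety over an algebraically closed field $L_0\subset\C$, let $K\subset\operatorname{End}(A)\otimes\Q$ be a number field containing the identity, and let $0\ne\delta\in H_1(A,\Q)$. Let $J$ consist of more than half of the embeddings $K\to\C$. Then the numbers $\frac1{2\pi i}\int_\delta\eta$, with $\eta$ in the $\sigma$-eigenspace of $\HdR(A/L_0)$ and $\sigma\in J$, generate over $L_0$ a field of transcendence degree at least two over $\Q$.
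\end{coro}

\begin{proof}
Let $L$ be the algebraic closure of that field and let $U=K\delta$. The eigencomponents $\delta_\sigma\in U\otimes L$ of $\delta$ are linearly independent. On the $\sigma$-eigenspace $\delta_\sigma$ has the same periods as $\delta$, and on the others its periods vanish. So $\trdeg L\le1$ would contradict Corollary~\ref{cor:dual}.
\end{proof}

\section{Values of the systems attached to hyperbolic triangles}

\subsection{Triangle groups and normalized solutions}\label{sec:tri}
Fix integers $n,m\ge2$ with $\frac1n+\frac1m<1$; we do not assume $n\le m$. For $a,b>0$ with $a+b<1$ let $\mathcal T(a,b)$ be the hyperbolic triangle with vertices $e^{\pi ia}$, $-e^{-\pi ib}$, $\infty$. Its angles are $\pi a,\pi b,0$. The group $\Delta=\Delta(n,m,\infty)$ consists of the even products of reflections in the sides of $\mathcal T(\frac1n,\frac1m)$. We call the finite vertices of this triangle $e_n,e_m$, and we normalize the Hauptmodul by $t(\infty)=0$, $t(e_n)=1$, $t(e_m)=\infty$.

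Let $\sigma_1=\mathrm{id},\dots,\sigma_h$ be the embeddings of $K=\Q(\cos\frac\pi n,\cos\frac\pi m)$. For each $j$ there is a unique pair $(a_j,b_j)=(k_j/n,r_j/m)$ with $a_j,b_j>0$, $a_j+b_j<1$ and
\begin{equation}\label{eq:pairs}
(\cos\pi a_j,\cos\pi b_j)=\pm\bigl(\sigma_j\cos\tfrac\pi n,\ \sigma_j\cos\tfrac\pi m\bigr).
\end{equation}
We set
\[
\alpha_j=\frac{1-a_j+b_j}2,\qquad\beta_j=\frac{1-a_j-b_j}2=\frac{N_j}{2mn},\qquad\lambda_j=2\cos\pi a_j+2\cos\pi b_j .
\]
The component $\phi_j$ of the modular embedding is the conformal map $\mathcal T(\frac1n,\frac1m)\to\mathcal T(a_j,b_j)$ that respects the vertices, extended to $\Po$ by reflection~\cite{CW}. It satisfies $\phi_j\circ\gamma=\rho_j(\gamma)\circ\phi_j$, where $\rho_j\colon\Delta\to\PSL(\R)$ is given on the standard generators by
\begin{equation}\label{eq:rho}
\rho_j(\mathsf S)=\begin{pmatrix}-2\cos\pi a_j&1\\-1&0\end{pmatrix},\qquad
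\rho_j(\mathsf T)=\begin{pmatrix}1&\lambda_j\\0&1\end{pmatrix}.
\end{equation}
Up to conjugation by $\tau\mapsto\pm\tau$, this is Galois conjugation by $\sigma_j$.

We take $D_j=\frac{\lambda_j}{2\pi i}\frac{d}{d\phi_j}$, so that $D_jt/t\to1$ at the cusp. After this rescaling, the solutions of~\eqref{eq:sys} given in~\cite[Theorem~3.1]{BN} are the holomorphic functions on $\Po$ determined by $Q_j(\infty)=R_j(\infty)=1$ and
\begin{equation}\label{eq:sol}
Q_j^{N_j}=\frac{(D_jt)^n}{t^n(1-t)^{n-k_j}},\qquad R_j^n=(1-t)\,Q_j^m,\qquad P_j=\beta_j\,D_j\log(t\,Q_j^m).
\end{equation}
Outside the elliptic points $\Delta e_n\cup\Delta e_m$, we have $t\ne0,1,\infty$, and $D_jt$ and $Q_j$ do not vanish.

The roles of $n$ and $m$ are symmetric. Translation by $2\cos\frac\pi n$ takes $\mathcal T(\frac1m,\frac1n)$ to a mirror image of $\mathcal T(\frac1n,\frac1m)$, and so identifies $\Delta(m,n,\infty)$ with $\Delta$. By~\eqref{eq:sol}, this replaces
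\begin{equation}\label{eq:sym}
(t,a_j,b_j,P_j,Q_j,R_j)\qquad\text{by}\qquad\bigl(t/(t-1),b_j,a_j,P_j,R_j,Q_j\bigr).
\end{equation}

Below, $B$ is Euler's Beta function, and $x\sim y$ means that $x/y$ is a non-zero algebraic number. The first identity of the next lemma is the inversion formula of~\cite[Corollary~3.3]{BN}.

\begin{lemma}\label{lem:val}
\begin{enumerate}[wide=0pt]
\item Let $u_j(z)=F(\alpha_j,\beta_j;1;z)$. Near the cusp,
\[
Q_j^{m\beta_j}=u_j(t),\qquad P_j=(1-t)^{1-a_j}\,u_j(t)\bigl(\beta_ju_j(t)+t\,u_j'(t)\bigr).
\]
\item Let $\gamma\in\Delta$, let $(c,d)$ be the lower row of $\rho_j(\gamma)$, and put $\epsilon=c\phi_j+d$. Then
\[
(D_jt)\circ\gamma=\epsilon^2D_jt,\qquad Q_j^{N_j}\circ\gamma=\epsilon^{2n}Q_j^{N_j},\qquad P_j\circ\gamma=\epsilon^2P_j+\frac{\lambda_j}{2\pi i}\,c\,\epsilon .
\]
\item If $\tau\in\Delta e_n$, then $P_j(\tau)\sim1/\pi$, $\;Q_j(\tau)^{m\beta_j}\sim B(\alpha_j,\beta_j)/\pi$, and $R_j(\tau)=0$.
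\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Schwarz's theory of triangle maps, $2\pi i\phi_j/\lambda_j=\tilde u_j(t)/u_j(t)$, where $\tilde u_j=u_j\log z+O(1)$ is a second solution of the hypergeometric equation. The Wronskian of $u_j,\tilde u_j$ is $z^{-1}(1-z)^{a_j-1}$. Hence $D_jt=t(1-t)^{1-a_j}u_j(t)^2$, and we substitute this in~\eqref{eq:sol}.

(2) This follows from~\eqref{eq:sol} and the chain rule $(D_jf)\circ\gamma=\epsilon^2D_j(f\circ\gamma)$.

(3) The number $\phi_j(\tau)$ is algebraic, since it lies in the $\rho_j(\Delta)$-orbit of $e^{\pi ia_j}$. Let $\gamma$ generate the stabilizer of $\tau$. Then $\rho_j(\gamma)$ is a non-trivial rotation about $\phi_j(\tau)$, so $c\neq0$ and $|\epsilon(\tau)|=1$. The last formula in (2) gives
\[
P_j(\tau)=\frac{\lambda_j}{4\pi\operatorname{Im}\phi_j(\tau)}\sim\frac1\pi .
\]
By (2) we have $Q_j(\tau)\sim Q_j(e_n)$. Along the side from $\infty$ to $e_n$ the function $t$ runs from $0$ to $1$. Gauss's summation formula and the reflection formula give
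\[
Q_j(e_n)^{m\beta_j}=\frac{\Gamma(1-\alpha_j-\beta_j)}{\Gamma(1-\alpha_j)\Gamma(1-\beta_j)}\sim\frac{B(\alpha_j,\beta_j)}{\pi}.
\]
Finally $R_j(\tau)=0$ by~\eqref{eq:sol}.
\end{proof}

We also need the Galois action on the hypergeometric parameters. We write $\{x\}$ for the fractional part of $x$.

\begin{lemma}\label{lem:gal}
Let $s$ be prime to $2mn$, and let $\sigma_j$ be the restriction to $K$ of the automorphism $e^{\pi i/mn}\mapsto e^{\pi is/mn}$. Then, up to order, $(\{s\alpha_1\},\{s\beta_1\})$ equals $(\alpha_j,\beta_j)$ or $(1-\alpha_j,1-\beta_j)$.
\end{lemma}

\begin{proof}
Write $\alpha=\{s\alpha_1\}=s\alpha_1-p$ and $\beta=\{s\beta_1\}=s\beta_1-p'$; both lie in $(0,1)$. Put $a=|1-\alpha-\beta|$ and $b=|\alpha-\beta|$. Then $a+b=\max(|1-2\alpha|,|1-2\beta|)<1$. Since $s$ is odd,
\[
(\cos\pi a,\cos\pi b)=(-1)^{p+p'}\bigl(\cos\tfrac{\pi s}n,\cos\tfrac{\pi s}m\bigr).
\]
In particular $a,b>0$, and $(a,b)=(a_j,b_j)$ by~\eqref{eq:pairs}. The four choices of signs in $1-\alpha-\beta=\pm a_j$ and $\alpha-\beta=\pm b_j$ give the four stated possibilities.
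\end{proof}

\subsection{Cyclic covers and hypergeometric values}
Let $L\subset\C$ be algebraically closed, and let $z_1,\dots,z_p\in L$ be distinct. Let $\nu_1,\dots,\nu_p\in\Q\smallsetminus\Z$ have least common denominator $N$, and assume $\sum_i\nu_i\notin\Z$. The equation
\[
f^N=\pm\prod_i(x-z_i)^{N\nu_i},\qquad x\ne z_1,\dots,z_p,
\]
with a fixed sign, defines a smooth connected affine curve $C^\circ$ over $L$. For each $s\in(\Z/N)^\times$, let $f_s$ be a product of $\pm f^s$ with integral powers of the $x-z_i$.

\begin{prop}\label{prop:cyc}
Let $\delta$ be a closed loop on $C^\circ(\C)$. Suppose that, for more than half of the $s\in(\Z/N)^\times$, the $p$ numbers
\[
\frac1{2\pi i}\int_\delta\frac{f_s\,dx}{x-z_l}\qquad(l=1,\dots,p)
\]
lie in $L$ and are not all zero. Then $\trdeg_\Q L\ge2$.
\end{prop}

\begin{proof}
Let $C$ be the smooth completion of $C^\circ$. Let $\iota$ be the automorphism $f\mapsto\zeta f$, where $\zeta=e^{2\pi i/N}$, and put $\delta_s=\frac1N\sum_{l\bmod N}\zeta^{-ls}\iota^l_*\delta$. The sum of the $\delta_s$ over $s\in(\Z/N)^\times$ is a rational cycle, annihilated by the $N$-th cyclotomic polynomial in $\iota_*$. It generates a $\Q[\iota_*]$-module $U\subset H_1(C,\Q)$ of dimension at most $|(\Z/N)^\times|$, and these $\delta_s$ lie in $U\otimes L$. Let $s$ be one of the classes in the hypothesis.

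We first show that all de Rham periods over $\delta_s$ lie in $2\pi iL$. A class in $\HdR(C/L)$ is represented on the affine curve $C^\circ$ by a regular form defined over $L$. Its integral over $\delta_s$ is the integral over $\delta$ of its $\zeta^s$-eigencomponent. This component is $f_sG(x)\,dx$ with $G\in L[x,(x-z_1)^{-1},\dots,(x-z_p)^{-1}]$. The exponents of $f_s$ at the $z_l$ and at $\infty$ are not integers. So by subtracting $L$-multiples of $d(f_s(x-z_l)^{-e})$ and $d(f_sx^e)$, with $e\ge1$, we can remove the multiple poles and the polynomial part of $G$. What remains is an $L$-linear combination of the forms $f_s\,dx/(x-z_l)$, as required.

Next, these forms have no residues. Indeed, each point of $C\smallsetminus C^\circ$ is fixed by a non-trivial power of $\iota$, which preserves the residue and multiplies the form by a constant different from $1$. So the forms define classes in $H^1(C,\C)$. One of them has a non-zero integral over $\delta_s$, whence $\delta_s\ne0$ in $H_1(C,\C)$.

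These $\delta_s$ lie in distinct eigenspaces, so they are linearly independent. There are more than $\frac12\dim U$ of them. Corollary~\ref{cor:dual}, applied to the Jacobian of $C$, gives the result.
\end{proof}

\begin{prop}\label{prop:hyp}
Let $\alpha,\beta\in(0,1)$ be rational with least common denominator $N$, and put $F_s(z)=F(\{s\alpha\},\{s\beta\};1;z)$. Let $I$ contain more than half of the elements of $(\Z/N)^\times$. Continue the $F_s$ along a common path in $\C\smallsetminus\{0,1\}$, from a point near $0$ to an arbitrary point $z$. Then at least two of the numbers
\[
z,\qquad F_s(z),\quad F_s'(z)\qquad(s\in I)
\]
are algebraically independent over $\Q$.
\end{prop}

\begin{proof}
Take $(z_1,z_2,z_3)=(0,1,z)$ and
\[
f=(1-x)^{-\alpha}(1-z/x)^{-\beta},\qquad f_s=(1-x)^{-\{s\alpha\}}(1-z/x)^{-\{s\beta\}}.
\]
The exponents $\beta,-\alpha,-\beta$ and their sum are not integers. For $0<|z|<1$, let $\delta$ be a circle $|x|=\rho$ with $|z|<\rho<1$, lifted by the principal branch of $f$. Multiplying the binomial series, we find that the three integrals of Proposition~\ref{prop:cyc} are
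\[
F_s(z),\qquad-\frac{zF_s'(z)}{\{s\alpha\}},\qquad F_s(z)+\frac{zF_s'(z)}{\{s\beta\}}.
\]
The curves $C^\circ$ form a topologically locally trivial family over $\C\smallsetminus\{0,1\}$. So these formulae persist when $\delta$ is transported along the path. The numbers $F_s(z)$ and $F'_s(z)$ are not both zero, because $z$ is a regular point of the hypergeometric equation. Now apply Proposition~\ref{prop:cyc} to the algebraic closure $L$ of the field generated by the listed numbers.
\end{proof}

\subsection{Algebraic independence of the solutions and of their values}

\begin{theo}\label{thm:main}
Let $P_j,Q_j,R_j$ be the solutions~\eqref{eq:sol} of system~\eqref{eq:sys}, and let $J\subset\{1,\dots,h\}$.
\begin{enumerate}[wide=0pt]
\item If $|J|>h/2$, then for every $\tau\in\Po$
\[
\trdeg_\Q\Q\bigl(P_j(\tau),Q_j(\tau),R_j(\tau):j\in J\bigr)\ge2 .
\]
\item If the pairs $(k_j,r_j)$, $j\in J$, are distinct, then the functions $t$ and $\phi_j,P_j,Q_j$ $(j\in J)$ are algebraically independent over $\C$.
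\end{enumerate}
\end{theo}

\begin{proof}
(1) Let $L$ be the algebraic closure in $\C$ of the field in the statement. Put $(\alpha,\beta)=(\alpha_1,\beta_1)$; their least common denominator $N$ divides $2mn$. The group $(\Z/2mn)^\times$ surjects onto both $\mathrm{Gal}(K/\Q)$ and $(\Z/N)^\times$. Let $I\subset(\Z/N)^\times$ be the image of the preimage of $\{\sigma_j:j\in J\}$. It contains more than half of $(\Z/N)^\times$. By Lemma~\ref{lem:gal}, for each $s\in I$ there is $j\in J$ such that, up to order,
\begin{equation}\label{eq:match}
(\{s\alpha\},\{s\beta\})=(\alpha_j,\beta_j)\quad\text{or}\quad(1-\alpha_j,1-\beta_j).
\end{equation}

\smallskip
\noindent\emph{Case 1: $\tau$ is not elliptic.} Then $z=t(\tau)$ lies in $L\smallsetminus\{0,1\}$, by~\eqref{eq:sol}. Join a point near the cusp to $\tau$ by a path avoiding the elliptic points, and continue the identities of Lemma~\ref{lem:val}(1) along it. For $j\in J$ the first identity gives $u_j(z)\in L^\times$. The second then gives $u_j'(z)\in L$. By~\eqref{eq:match} and Euler's transformation, each $F_s$ with $s\in I$ equals $u_j$ or $(1-z)^{-a_j}u_j$ for some $j\in J$. So $F_s(z),F_s'(z)\in L$, and Proposition~\ref{prop:hyp} gives $\trdeg L\ge2$.

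\smallskip
\noindent\emph{Case 2: $\tau$ is elliptic.} By~\eqref{eq:sym} we may assume $\tau\in\Delta e_n$. By Lemma~\ref{lem:val}(3), $L$ contains $\pi$ and the numbers $B(\alpha_j,\beta_j)$, $j\in J$. Since $B(1-\alpha_j,1-\beta_j)\sim\pi/B(\alpha_j,\beta_j)$, it contains $B(\{s\alpha\},\{s\beta\})$ for all $s\in I$. We apply Proposition~\ref{prop:cyc} with
\[
f=x^\alpha(1-x)^\beta,\qquad f_s=x^{\{s\alpha\}}(1-x)^{\{s\beta\}},
\]
which is allowed because $\alpha+\beta=1-\frac1n\notin\Z$. For $\delta$ we take a lift of the Pochhammer loop around $0$ and $1$. The integrals of $f_s\,dx/x$ and $f_s\,dx/(x-1)$ over $\delta$ are both $\sim B(\{s\alpha\},\{s\beta\})$. As $\pi\in L$, the proposition gives $\trdeg L\ge2$.

\smallskip
(2) Let $Z$ be the Zariski closure of the image of $(\rho_j)_{j\in J}$ in $\PSL(\C)^J$. The group $\rho_j(\Delta)$ contains two parabolic elements with different fixed points, so $Z$ surjects onto each factor. Suppose that $Z$ does not surject onto the product of two factors $j\neq j'$. By Goursat's lemma its image is the graph of an algebraic automorphism of $\PSL(\C)$, so $\rho_j$ and $\rho_{j'}$ are conjugate. The quantities
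\[
(\operatorname{tr}\mathsf S)^2,\qquad(\operatorname{tr}\mathsf T^{-1}\mathsf S)^2,\qquad\operatorname{tr}\mathsf S\cdot\operatorname{tr}\mathsf T\cdot\operatorname{tr}\mathsf T^{-1}\mathsf S
\]
are conjugation invariants and do not depend on the lifts of $\mathsf S,\mathsf T$ to $\mathrm{SL}_2$. By~\eqref{eq:rho}, their values for $\rho_j$ are $4\cos^2\pi a_j$, $4\cos^2\pi b_j$ and $-8\cos\pi a_j\cos\pi b_j$. Together with $\lambda_j>0$ they determine $(a_j,b_j)$, which contradicts the hypothesis. So $Z$ surjects onto every pair of factors. As the factors are simple and non-abelian, $Z=\PSL(\C)^J$.

Now let $\Psi$ be a polynomial relation between $t$ and the functions $\phi_j,D_jt,P_j$ $(j\in J)$. Fix a non-elliptic $\tau$, and evaluate the relation at the points $\gamma\tau$, $\gamma\in\Delta$. By Lemma~\ref{lem:val}(2) and Zariski density, $\Psi(t(\tau),\cdot)$ vanishes on the image of the product over $j\in J$ of the rational maps $\PSL(\C)\dashrightarrow\C^3$,
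\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}\longmapsto\Bigl(\frac{a\phi_j(\tau)+b}{\epsilon},\ \epsilon^2D_jt(\tau),\ \epsilon^2P_j(\tau)+\frac{\lambda_j}{2\pi i}c\,\epsilon\Bigr),\qquad\epsilon=c\phi_j(\tau)+d .
\]
Each of these maps is dominant. Indeed $D_jt(\tau)\ne0$, so the last two coordinates can be prescribed generically through $\epsilon$ and $c$, and the first can then be moved by a translation. Hence $\Psi(t(\tau),\cdot)=0$ for all such $\tau$, and $\Psi=0$. By~\eqref{eq:sol} we may replace $D_jt$ by $Q_j$.
\end{proof}

\begin{coro}[Transcendence degree of the values]
Let $h_0$ be the number of distinct pairs $(k_j,r_j)$. Let $d(\tau)$ be the transcendence degree over $\Q$ of the field generated by all $3h$ numbers $P_j(\tau),Q_j(\tau),R_j(\tau)$. Then
\[
2\le d(\tau)\le2h_0+1\qquad\text{for every }\tau\in\Po,
\]
and the upper bound is attained outside a countable set.
\end{coro}

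\begin{proof}
The lower bound is part (1) of Theorem~\ref{thm:main}. The upper bound follows from $R_j^n=(1-t)Q_j^m$, or from $Q_j(\tau)=0$ when $t(\tau)=\infty$. By part (2), each non-zero polynomial over $\Q$ in $t$ and the $2h_0$ distinct functions $P_j,Q_j$ has only countably many zeros.
\end{proof}

\begin{coro}[No common algebraic value]
If $|J|>h/2$, there is no $\tau\in\Po$ at which the numbers $P_j(\tau),Q_j(\tau)$ $(j\in J)$ are all algebraic.
\end{coro}

\begin{proof}
At an elliptic point $P_j(\tau)\sim1/\pi$. At any other such point, all the $R_j(\tau)$ with $j\in J$ would be algebraic over $\Q(t(\tau))$, against Theorem~\ref{thm:main}(1).
\end{proof}

\subsection{Examples}

\subsubsection{The group $\Delta(2,7,\infty)$}
Here $h=3$, and the p(\alpha_j,\beta_j)$ are $(\frac9{28},\frac5{28})$, $(\frac{11}{28},\frac3{28})$ and $(\frac{13}{28},\frac1{28})$. Any two of the three systems suffice in Theorem~\ref{thm:main}(1). For instance, for every algebraic $z$ with $0<|z|<1$, the values at $z$ of
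\[
F\Bigl(\frac9{28},\frac5{28};1;z\Bigr),\qquad F\Bigl(\frac{11}{28},\frac3{28};1;z\Bigr)
\]
and of their first derivatives include two algebraically independent numbers.

\subsubsection{The group $\Delta(2,5,\infty)$}\label{sec:25}
Here $h=2$, and the pairs $(\alpha_j,\beta_j)$ are $(\frac7{20},\frac3{20})$ and $(\frac9{20},\frac1{20})$. At every point, two of the six values are algebraically independent. This is optimal. Gauss's multiplication formula gives
\[
\Gamma(\tfrac1{20})\Gamma(\tfrac9{20})\Gamma(\tfrac{13}{20})\Gamma(\tfrac{17}{20})=4\cdot5^{1/4}\pi^2 ,
\]
so $B(\frac9{20},\frac1{20})\sim B(\frac7{20},\frac3{20})$ by the reflection formula. By Lemma~\ref{lem:val}(3), all six values at $e_2=i$ are algebraic over $\Q\bigl(\pi,B(\frac7{20},\frac3{20})\bigr)$. Hence $d(i)=2$.

This group also shows where our method stops. The set $J=\{1\}$ has exactly $h/2$ elements. It leads to the case of equality in Theorem~\ref{thm:ab}, which cannot be excluded in general, by Remark~\ref{rem:sharp}. At the point $e_5$, Lemma~\ref{lem:val}(3), the symmetry~\eqref{eq:sym} and the duplication formula give
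\[
P_1(e_5)\sim\frac1\pi,\qquad Q_1(e_5)=0,\qquad R_1(e_5)^{3/10}\sim\frac{B(\frac{13}{20},\frac3{20})}{\pi}\sim\frac{\Gamma(1/5)^2}{\pi\,\Gamma(2/5)}.
\]
So the conclusion of Theorem~\ref{thm:main}(1) for $J=\{1\}$ and $\tau=e_5$ is equivalent to the algebraic independence of $\pi$ and $\Gamma(1/5)^2/\Gamma(2/5)$.

\end{document}
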